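# Robustly Learning Halfspaces under Every Product Distribution in Fully Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that independence of the features suffices for learning halfspaces robustly in polynomial time. Under an arbitrary unknown product distribution on $\mathbb R^d$ and adversarial label noise, our algorithm runs in time $\mathrm{poly}(d,1/\varepsilon)$ and achieves error $\mathrm{opt}\cdot\mathrm{polylog}(1/\mathrm{opt})+\varepsilon$. The coordinates may be discrete, sparse or heavy-tailed. Earlier algorithms at this level of generality either take time $d^{\mathrm{poly}(1/\varepsilon)}$ or lose a factor that grows with $d$. Even on the uniform hypercube, the best published polynomial-time bound was $\mathrm{opt}^{1/25}+\varepsilon$. The algorithm also tolerates contamination, and it learns single-index models with any unknown monotone activation.

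The main ingredient is a structure theorem. Every dense part of a product distribution contains a large, efficiently computable piece whose coordinates are nearly uncorrelated outside a subspace of polylogarithmic dimension.

## 1 Introduction

Polynomial-time algorithms for learning halfspaces with adversarial noise rely on the shape of the feature distribution. The classical ones assume a Gaussian or log-concave density [ABL17, DKS18]. Chandrasekaran, Klivans, Stavropoulos and Vasilyan [CKSV25] recently treated the basic discrete case. On the uniform hypercube they obtain error $O(\mathrm{opt}^{1/25})+\varepsilon$, where $\mathrm{opt}$ is the error of the best halfspace.

Their proof still passes through the Gaussian: after the largest weights are set aside, the rest of the linear form obeys the Berry–Esseen theorem. This fails for many ordinary discrete features. If each coordinate is a bit that equals $1$ with probability $1/d$, then even a sum with equal weights is nearly Poisson. Categorical and heavy-tailed features raise the same difficulty. In all these cases the only structure left is independence, which leads to the following question.

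> **Does independence of the features, with no other assumption, make halfspaces robustly learnable in polynomial time?**

We prove that it does, with an error that is optimal up to logarithmic factors. For every product distribution, we achieve

$$O\big(\mathrm{opt}\cdot\log^{32}(2/\mathrm{opt})\big)+\varepsilon$$

in time $\mathrm{poly}(d,1/\varepsilon)$ (Theorem 11). The algorithm need not know the distribution, and no moment of any coordinate need exist. It competes with the larger class of *additive threshold functions* $\mathrm{sign}(w_1(x_1)+\dots+w_d(x_d))$. Here each $w_i$ is any monotone function, or any function at all if coordinate $i$ is categorical.

| Marginal | Error | Runtime | Reference |
|---|---|---|---|
| arbitrary | $O(d\cdot\mathrm{opt})+\varepsilon$ | $\mathrm{poly}(d,1/\varepsilon)$ | [KL93] |
| any product | $\mathrm{opt}+\varepsilon$ | $d^{\mathrm{poly}(1/\varepsilon)}$ | [BOW10, HY22] |
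| uniform hypercube | $\mathrm{opt}^{\Omega(1)}+\varepsilon$ | $\mathrm{poly}(d)\,2^{\mathrm{poly}(1/\varepsilon)}$ | [OS11] |
| uniform hypercube | $O(\mathrm{opt}^{1/25})+\varepsilon$ | $\mathrm{poly}(d,1/\varepsilon)$ | [CKSV25] |
| **any product** | $\tilde O(\mathrm{opt})+\varepsilon$ | $\mathrm{poly}(d,1/\varepsilon)$ | **This work** |

*Table 1: Agnostic learning of halfspaces.*

The same algorithm gives two further results.

- If an $\eta$ fraction of the examples is replaced adversarially, the error is $\tilde O(\mathrm{opt}+\eta)+\varepsilon$ (Theorem 12). The hypercube bound in [CKSV25] is $O(\eta^{1/49})+\varepsilon$.
- For real-valued labels, we obtain squared loss $\tilde O(\mathrm{opt})+\varepsilon$ against all models $\sigma(\sum_i w_i(x_i))$ with a bounded monotone activation $\sigma$ (Theorem 13). No Lipschitz or norm bound is needed. This answers the question of [CKSV25] on whether robust learning over the hypercube extends to other activations.

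Our hypotheses are improper, and the exponent of the running time is a very large constant. The contamination result assumes access to clean unlabeled examples, as is the case when the marginal is known. We do not know how to remove the logarithmic factors for general product distributions.

### Related Work

**Continuous Distributions.** Error $O(\mathrm{opt})+\varepsilon$ is achievable for homogeneous halfspaces under log-concave marginals [ABL17], and for all halfspaces under the Gaussian [DKS18]. Diakonikolas, Kane and Ma [DKM26] obtain $\tilde O(\mathrm{opt})+\varepsilon$ for all halfspaces under log-concave marginals. Our outer scheme follows theirs: smooth boosting, with a weak learner that cuts a dense sub-measure down to a well-behaved piece. Log-concavity survives a cut by a halfspace, but independence does not, so our pieces and their analysis are different.

**Discrete and Product Distributions.** Polynomial regression reaches $\mathrm{opt}+\varepsilon$ in time $d^{\mathrm{poly}(1/\varepsilon)}$ on the hypercube [KKMS08], under all product distributions [BOW10, HY22], and under some dependent distributions [CGMV26]. For that error, statistical query algorithms need such a running time already under the Gaussian [DKPZ21]. Algorithms based on Chow parameters [OS11, DDFS14] are superpolynomial in $1/\varepsilon$. With no assumption on the marginal, there is strong evidence that a guarantee like ours is impossible [Dan16, Tie23].

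**Sources of Our Techniques.** Our structure theorem is in the spirit of entropy-efficient decompositions [Eld20] and density-restoring partitions [GPW17, KMR17]. We bound eigenvectors by an argument modeled on the Doeblin–Fortet inequality [DF37]. We also use outlier removal by leverage [DV04], filtering [KLS09, DKK+16], a closure argument from expander decoding [SS96], potential-based boosting [KK09], and discretization by samples [HY22].

## 2 Brief Technical Overview

**Algorithm Outline.** After discretization, each coordinate takes polynomially many values. Boosting reduces the problem to the following task. We are given a reweighting of the sample of mass at least $\delta$. We must find either a weak hypothesis or a sub-measure in which a $1/\mathrm{polylog}(1/\delta)$ fraction is noise. In the second case we discard that sub-measure and charge it to $\mathrm{opt}$. The task is solved in three phases.

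- **Phase 1: Find a regular piece.** Restrict the measure by halfspaces until the operator of cross-correlations between coordinates has few eigenvalues of magnitude above a small constant $c$.
- **Phase 2: Look for a weak hypothesis.** Test an explicit list of functions for correlation with the labels.
- **Phase 3: Filter.** If no test succeeds, reduce the weight of examples that have high leverage in the exceptional eigenspace, and repeat.

**Finding a Regular Piece.** We maintain a product distribution that dominates the current measure. If an exceptional eigenvector has a heavy tail, then by the eigenvalue equation a large value in one coordinate predicts a large total in the others. Under the product distribution this joint event is rarer, by a constant factor in the exponent. Restricting to it therefore gains a fixed power of the mass that it loses, so all restrictions together lose only a $\mathrm{poly}(1/\delta)$ factor. Once the exceptional eigenvectors are bounded, a moment inequality shows that there are few of them.

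**Finding a Weak Hypothesis.** On clean examples, $y\,w(x)=|w(x)|$. However, $w$ may be heavy-tailed or nearly zero on most of the piece, so a little noise can cancel this correlation. We instead consider $w(x)\omega(x)$, where $\omega$ is an approximate majorant of $|w|$ built from the leverage and the large coefficients of $w$. Regularity forces $\omega$ to be small on the noise unless the noise has high leverage. In that case Phase 3 removes it.

## 3 Notation and Roadmap

**Notation.** Until Section 7.2 the domain is $\Omega=\Omega_1\times\dots\times\Omega_d$, with $d\ge2$ and $|\Omega_i|\le q$. A *value* is a pair $v=(i,a)$ with $a\in\Omega_i$. We write $v\in x$ if $x_i=a$, and $\mathbb 1_v(x)$ for the indicator of this event. A vector $u$ indexed by values defines the additive function

$$u(x)=\sum_{v\in x}u_v=\sum_i u_i(x_i).$$

Halfspaces and polynomials are always in the variables $\mathbb 1_v$. For a product distribution $Q$, we write $Q(v)$ for the probability that $v\in x$.

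Fix $\delta\in(0,1/2]$ and set

$$L=\ln(1/\delta)+3,\qquad c=10^{-4},\qquad c'=c/32 .$$

All implicit constants are absolute. We write $\mathrm{poly}$ for $(dq/\delta)^{O(1)}$, and call a quantity *noticeable* if it is at least $1/\mathrm{poly}$. Running times are also polynomial in the number of examples. We count operations over the reals, with eigendecomposition, $\exp$, $\ln$ and one-dimensional root finding as primitives.

A *weighting* $\mu$ gives a nonnegative mass to each example $(x,y)$ in a finite list. Its total mass is $|\mu|$. Each example is either *clean* or *corrupted*, and the algorithm is not told which. We write $\mu^{\rm cl}$ and $\mu^{\rm cor}$ for the two parts.

Let $\mathcal A$ be the class of intersections of at most $4L$ threshold sets of polynomials of degree at most four. Its VC dimension is $\mathrm{poly}$.

**Assumption 1.** We are given a weighting $\mu_0$ with $|\mu_0|\le1$ and a product distribution $Q^0$ with every $Q^0(v)\ge1/(dq)$, such that:

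1. the clean examples satisfy $y=\mathrm{sign}(w(x))$ for an unknown additive function $w$;
2. $\mu_0^{\rm cl}(A)\le4Q^0(A)+\xi$ for every $A\in\mathcal A$.

Here $\xi=1/\mathrm{poly}$ is sufficiently small. It is chosen last, and no other parameter depends on it. The assumption passes to every $\mu\le\mu_0$. By the classical bound on integer weights [MTT61], we may take $|w(x)|\ge1$ for all $x$ and $|w_v|\le2^{O(dq\log dq)}$.

**Definition 2.** A *$\beta$-witness* for $\mu$ is a weighting $\mu'\le\mu$ of noticeable mass with $|\mu'^{\rm cor}|\ge\beta|\mu'|$.

**Roadmap.** Sections 4 and 5 analyze Phases 1 and 2. Section 6 combines them with the filter into a procedure WeakLearn, which returns a witness or a hypothesis with advantage at least $\alpha=1/\mathrm{poly}$. Section 7 analyzes Algorithm 1 and proves the main theorem. Sections 8 and 9 give the two extensions.

> **Algorithm 1: Learn$(\delta,\mu_0,Q^0)$**
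>
> 1. Set $\bar\mu=\mu_0$ and $F\equiv0$.
> 2. Let $\mu=\bar\mu\cdot\min\{1,(1-yF(x))_+\}$. If $|\mu|<\delta$, return $\mathrm{sign}(F)$.
> 3. Run WeakLearn$(\mu)$. If it returns a hypothesis $h$, set $F\leftarrow F+\alpha h$. If it returns a witness $\mu'$, set $\bar\mu\leftarrow\bar\mu-\mu'$. Go to step 2.

## 4 Finding a Regular Piece

### 4.1 Definitions and Theorem Statement

Let $Q$ be a product distribution. Call the values in its support *live*. Let $\nu$ be a weighting of mass one whose examples contain only live values, and put $p(v)=\nu(v\in x)$ and $p(V)=\sum_{v\in V}p(v)$. Expectations without a subscript are under $\nu$. We say that $Q$ *dominates* $\nu$ if:

- **(D1)** $1/(dq)\le Q(v)\le8p(v)$ for every live $v$;
- **(D2)** $\mathbb E[f\,\mathbb 1_{\rm clean}]\le e^{2L}\,\mathbb E_Qf+\xi'\max f$ for every $f\ge0$ whose superlevel sets are threshold sets of degree at most four.

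Here $\xi'$ is a sufficiently small inverse polynomial. We will use the following observation twice. If $f\ge0$, $\max f\le\mathrm{poly}$, $\mathbb Ef$ is noticeable and $\mathbb E[f\mathbb 1_{\rm clean}]\le\frac12\mathbb Ef$, then $f\nu/\max f$ is a $\frac12$-witness.

Vectors are now indexed by live values. We use the inner product $\langle u,u'\rangle=\sum_vp(v)u_vu'_v$ and its norm $\|u\|$, and write $\|u\|_\infty=\max_v|u_v|$. A vector is *centered* if $\mathbb Eu_i(x_i)=0$ for every $i$. Define the *correlation operator* $B$ by

$$(Bu)_{(i,a)}=\sum_{j\ne i}\Big(\mathbb E[u_j(x_j)\mid x_i=a]-\mathbb E\,u_j(x_j)\Big).$$

Then $\langle u',Bu\rangle=\sum_{i\ne j}\mathrm{Cov}(u'_i,u_j)$. So $B$ is self-adjoint, its range consists of centered vectors, and

$$\mathbb E[u(x)u'(x)]=\langle u,(I+B)u'\rangle\qquad\text{for centered }u,u'.\tag{1}$$

Let $\mathcal E$ be the span of the eigenvectors of $B$ whose eigenvalues exceed $c$ in absolute value.

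**Definition 3.** Fix parameters $\Lambda=\Theta(L^3)$, $k=\Theta(L^8)$ and $\kappa=\Theta(L^{-14})$ with $\kappa\le1/(2\Lambda+2)^2$. We call $\nu$ *regular* if $p(v)\ge1/(8dq)$ for all live $v$ and the following hold.

- **(R1)** $\dim\mathcal E<k$, and $\|\phi\|_\infty\le\Lambda\|\phi\|$ for all $\phi\in\mathcal E$.
- **(R2)** If $\|u\|\le1$ and $\|u\|_\infty\le\theta$ with $\theta\ge1$, then $\mathbb E(u(x)-\mathbb Eu(x))^4=O(L^4\theta^4)$.
- **(R3)** If $u\ge0$ is supported on a set $V$ with $p(V)\le\kappa$, then $\mathbb E\sum_{i\ne j}u_i(x_i)u_j(x_j)\le2c\|u\|^2$.

**Theorem 4.** For suitable constants in Definition 3, there is a polynomial-time algorithm that, given $\nu$ and a $Q$ that dominates it, does one of the following.

1. It outputs a $\frac12$-witness for $\nu$.
2. It outputs an *increment*: an additive $g$ and a number $s$ such that $T=\{g\ge s\}$ satisfies
$$\nu(T)\ge e^{-O(L)}\qquad\text{and}\qquad\nu(T)^{1+c'}\ge32\,e^{-s}\,\mathbb E_Q\,e^{g(x)}.$$
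3. It correctly reports that $\nu$ is regular.

### 4.2 Proof

**Step 1: a moment certificate.** A *chaos* is a function

$$F(x)=\sum_ih_i(x_i)+\sum_{i<j}h_{ij}(x_i,x_j)$$

with values in a Euclidean space, in which each term has $Q$-mean zero in each argument. Put $h_{ji}(b,a)=h_{ij}(a,b)$. The *size* of $F$ is the square root of the largest of

$$\sum_i\mathbb E_Q|h_i|^2,\quad\sum_{i<j}\mathbb E_Q|h_{ij}|^2,\quad\max_{i,a}\sum_{j\ne i}\mathbb E_Q|h_{ij}(a,x_j)|^2,\quad\max|h_i|^2,\quad\max|h_{ij}|^2 .$$

By Lemma 14, a chaos of size at most one has $L^r(Q)$ norm $O(r^2)$.

Let $F$ be such a chaos, let $f=|F|^2\le d^4$, and let $r=\lceil2L\rceil$. For a suitable $s_0=\Theta(L^4)$ with $s_0\ge1$, we have $\mathbb E_Qf^r\le(s_0/e)^r$. Hence $\mathbb E_Q(f-s_0)_+\le\mathbb E_Qf^r/s_0^{r-1}\le s_0e^{-r}$. Applying (D2) to $(f-s_0)_+$ gives $\mathbb E[f\mathbb 1_{\rm clean}]\le3s_0$.

Maximizing $\mathbb E|F|^2$ over chaoses of size at most one is a semidefinite program in the Gram matrix of the vectors $h_i(a)$ and $h_{ij}(a,b)$. We solve it approximately. Either we find $F$ with $\mathbb E|F|^2\ge6s_0$, which gives a witness, or we certify that the optimum is at most $12s_0$. So from now on we may assume

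$$(\mathbb EF^2)^{1/2}\le O(L^2)\cdot\mathrm{size}(F)\qquad\text{for every real chaos }F.\tag{2}$$

For a vector $u$, let $\bar u_i=u_i-\mathbb E_Qu_i$. By (D1), $\sum_vQ(v)\bar u_v^2\le8\|u\|^2$. Also $\|\bar u\|_\infty\le2\|u\|_\infty$.

Take $u^\circ_v=1-Q(v)/p(v)\in[-7,1]$, and put $\chi=\|u^\circ\|^2$. Then $\mathbb E\bar u^\circ(x)=\chi$, so (2) gives $\chi\le O(L^2)\max\{\sqrt\chi,1\}$. Thus $\chi=O(L^4)$, and for every $u$,

$$|\mathbb Eu(x)-\mathbb E_Qu(x)|=|\langle u,u^\circ\rangle|\le O(L^2)\|u\|.\tag{3}$$

Now let $u$ be as in (R2), and expand

$$\bar u(x)^2=\sum_i\mathbb E_Q\bar u_i^2+\sum_i(\bar u_i^2-\mathbb E_Q\bar u_i^2)+\sum_{i<j}2\bar u_i\bar u_j .$$

The first sum is at most $8$, and the rest is a chaos of size $O(\theta^2)$. So $\mathbb E\bar u(x)^4=O(L^4\theta^4)$ by (2), which proves (R2).

**Step 2: an unbounded vector in $\mathcal E$ gives an increment or a witness.** Choose large constants $t_0,C_1,C_2$, in that order. Put $L'=C_1L$, $\rho=C_2L^2$ and $\Lambda=\rho L'$. Define

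$$\|u\|_\star=\inf\Big\{s>0:\ \sum_vp(v)\big(\cosh(u_v/s)-1\big)\le1\ \text{ and }\ \|u\|_\infty\le sL'\Big\}.$$

We have $\|u\|_\infty/L'\le\|u\|_\star\le\max\{\|u\|,\|u\|_\infty\}\le\sqrt{8dq}\,\|u\|$.

The maximum of $|\phi_v|/\|\phi\|$ over $\phi\in\mathcal E$ is attained at the projection of the $v$-th coordinate vector onto $\mathcal E$. So we can check the second part of (R1). If it fails, we obtain $u\in\mathcal E$ with $\|u\|_\star>\rho\|u\|$.

Let $G=\frac c2B^{-1}u\in\mathcal E$, so that $\|G\|\le\|u\|/2$. If $\|G\|_\star\ge\|u\|_\star$, replace $u$ by $G$ and repeat. Each replacement at least doubles $\|u\|_\star/\|u\|$, so there are $O(\log dq)$ of them. After rescaling, we have centered vectors with

$$BG=\tfrac c2u,\qquad\|G\|_\star<\|u\|_\star=1,\qquad\|G\|,\|u\|\le1/\rho .$$

By (3) and the choice of $C_2$, we also have $|\mathbb E_QG(x)|\le1$.

**Claim 5.** After possibly negating $G$ and $u$, we can find $t\in[t_0,L']$ and a nonempty set $V$ of values with $u_v\ge t$ on $V$, such that $t=L'$ or $p(V)\ge e^{-2t}$.

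*Proof.* If $\|u\|_\infty=L'$, take a single value attaining the maximum. Otherwise $\|u\|_\star=1$ implies

$$1=\sum_vp(v)(\cosh u_v-1)=\int_0^{L'}\sinh(t)\,p\{v:|u_v|\ge t\}\,dt .$$

The range $t\le t_0$ contributes at most $e^{t_0}\|u\|^2/2\le1/2$. If $p\{|u_v|\ge t\}<2e^{-2t}$ throughout $[t_0,L']$, the remaining range would contribute at most $e^{-t_0}<1/2$. So this inequality fails for some $t$, which we may take among the numbers $|u_v|$. Keep the sign that carries more mass. ∎

Put

$$z=\ln(1/p(V)),\qquad b=ct/4,\qquad b_{\max}=cL'/4 .$$

Then $z\ge0$, because $p(V)\le\|u\|^2/t^2\le1$. Moreover $(BG)_v\ge2b$ on $V$, and $b\ge ct_0/4\ge1$. By the claim, either $b=b_{\max}$ or $z\le8b/c$. Define

$$g_v=\max\{G_v,z\}+1\quad(v\in V),\qquad g_v=G_v\quad(v\notin V).$$

*The function $g$ has a light tail under $Q$.* Independence gives $\mathbb E_Qe^{g(x)}\le\exp\big(\sum_vQ(v)(e^{g_v}-1)\big)$. Using $e^\tau-1-\tau\le2(\cosh\tau-1)$, (D1) and $\|G\|_\star<1$, we get

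$$\sum_vQ(v)(e^{G_v}-1)\le16+1,\qquad\sum_{v\in V}Q(v)e^{g_v}\le8e\sum_{v\in V}p(v)(e^{G_v}+e^z)\le40e .$$

Therefore

$$\mathbb E_Qe^{g(x)}\le C_3:=e^{130}.\tag{4}$$

*The function $g$ has a heavier tail under $\nu$.* Let $\Delta(x)=g(x)-z-b$, and let $J(x)$ be the number of values of $V$ in $x$. For each such value $v$, we have $g(x)\ge z+J+G(x)-G_v$. Hence

$$\sum_{v\in V,\ v\in x}\big(G(x)-G_v-b\big)\le J(\Delta-J)\le\Delta_+^2 .$$

Since $G$ is centered, the left side has expectation $\sum_{v\in V}p(v)((BG)_v-b)\ge be^{-z}$. Thus

$$\mathbb E\Delta_+^2\ge e^{-z}.\tag{5}$$

Let $f=\Delta^2\,\mathbb 1[g\ge z+b_{\max}]$. On its support, $f\le(g-z)^2\le8e^{(g-z)/2}\le8e^{g-z}e^{-b_{\max}/2}$. Also $\max f\le\mathrm{poly}$ and $e^{-z}\ge1/(8dq)$. By (4), (D2) and the choice of $C_1$, it follows that $\mathbb E[f\mathbb 1_{\rm clean}]\le e^{-z}/4$. If $\mathbb Ef\ge e^{-z}/2$, we output the resulting witness.

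Otherwise, (5) gives

$$\frac{e^{-z}}2<\int_0^{b_{\max}-b}2\tau\,\nu(g\ge z+b+\tau)\,d\tau .\tag{6}$$

In particular $b<b_{\max}$, so $z\le8b/c$ and $c'z\le b/4$. Suppose that $\nu(g\ge s)<32C_3e^{-s/(1+c')}$ for all $s\in[z+b,z+b_{\max}]$. Then the integral in (6) is at most

$$256\,C_3\,e^{-z}\exp\Big(\frac{c'z-b}{1+c'}\Big)\le256\,C_3\,e^{-z}e^{-3b/8}.$$

For large $t_0$ this contradicts (6). So some $s$ in this range has $\nu(g\ge s)\ge32C_3e^{-s/(1+c')}$, and we find it by sorting. We have $s\le2L'+b_{\max}=O(L)$. Together with (4), this shows that $(g,s)$ is an increment.

**Step 3: bounded eigenvectors are few.** We may now assume $\|\phi\|_\infty\le\Lambda\|\phi\|$ on $\mathcal E$. Let $\phi^1,\dots,\phi^n$ be an orthonormal eigenbasis of $\mathcal E$, with eigenvalues $\lambda_l$. Then $\sum_l(\phi^l_v)^2\le\Lambda^2$ for every $v$. Consider the chaos

$$F(x)=\sum_l\mathrm{sign}(\lambda_l)\sum_{i\ne j}\bar\phi^l_i(x_i)\,\bar\phi^l_j(x_j).$$

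The kernel $K(v,v')=\sum_l\mathrm{sign}(\lambda_l)\phi^l_v\phi^l_{v'}$ satisfies

$$\sum_{v,v'}p(v)p(v')K(v,v')^2=n,\qquad\sum_{v'}p(v')K(v,v')^2\le\Lambda^2,\qquad|K|\le\Lambda^2 .$$

Centering under $Q$ and using (D1) lose only constant factors in these bounds. So $F$ has size $O(\sqrt n+\Lambda^2)$.

Put $\tau_{l,i}=\mathbb E_Q\phi^l_i$. This is minus the inner product of $\phi^l$ with the restriction of $u^\circ$ to coordinate $i$. By Bessel's inequality, both $\sum_l(\sum_i\tau_{l,i})^2$ and $\sum_{l,i}\tau_{l,i}^2$ are at most $\chi$. Hence

$$\mathbb EF=\sum_l\Big(|\lambda_l|+\mathrm{sign}(\lambda_l)\sum_{i\ne j}\tau_{l,i}\tau_{l,j}\Big)\ge cn-2\chi .$$

By (2), $cn\le O(L^4)+O(L^2)(\sqrt n+\Lambda^2)$. Thus $n=O(L^8)$, which proves (R1).

**Step 4: rare values seldom occur together.** By (1), (R1) and (R2), every eigenvalue of $B$ is at most $O(L^2\Lambda^2)=O(L^8)$. Let $u$ be as in (R3). Every unit $\phi\in\mathcal E$ has $|\langle u,\phi\rangle|\le\Lambda\sqrt\kappa\,\|u\|$. Also $(\mathbb Eu(x))^2\le\kappa\|u\|^2$. Since $u\ge0$,

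$$\mathbb E\sum_{i\ne j}u_iu_j\le\langle u,Bu\rangle+(\mathbb Eu(x))^2\le\big(c+O(L^8)\Lambda^2\kappa+\kappa\big)\|u\|^2 .$$

A sufficiently small $\kappa=\Theta(L^{-14})$ gives (R3), and Theorem 4 follows. ∎

## 5 Finding a Weak Hypothesis

### 5.1 Algorithm and Theorem Statement

Let $\nu$ be regular. Let $\mathcal E^+$ be the span of $\mathcal E$ and the all-ones vector, so that $\dim\mathcal E^+\le k$. Fix $\zeta_0=2^{-(dq)^C}$ for a large constant $C$. For $0<\zeta'\le\zeta_0$, equip $\mathcal E^+$ with the quadratic form

$$[\phi]^2=\mathbb E\,\phi(x)^2+\zeta'\sum_v\phi_v^2 .$$

Let $\psi^1,\psi^2,\dots$ be an orthonormal basis for this form. The *leverage* of $x$ is

$$\ell(x)=\sum_l\psi^l(x)^2=\max_{\phi\in\mathcal E^+\setminus\{0\}}\frac{\phi(x)^2}{[\phi]^2}.$$

We have $\mathbb E\ell\le k$. The all-ones vector shows that $\ell\ge1/2$ on the support of $\nu$.

Fix a cutoff $1\le M\le\mathrm{poly}$. A *test* is the product of $\mathbb 1[\ell\le M]$ and two functions from the list

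$$1,\qquad\mathbb 1_v,\qquad\psi^l/\sqrt M,\qquad|\psi^l|/\sqrt M .$$

There are $\mathrm{poly}$ tests, and each takes values in $[-1,1]$.

**Theorem 6.** There are $\beta_1=\Theta(L^{-32})$ and a noticeable $\alpha_1$ with the following property. Let $V$ be a set of values with $p(V)\le\kappa$. Let $\mathsf{Bad}$ be a set of examples that includes every example that is corrupted, contains a value of $V$, or has $\ell>M$. Suppose that

1. $\nu(\mathsf{Bad})\le\beta_1$;
2. $\nu(\mathsf{Bad}\cap\{v\in x\})\le9c\,p(v)$ for every live $v\notin V$;
3. $\mathbb E[\ell\,\mathbb 1_{\mathsf{Bad}}]\le c$.

Then some test $h$ has $|\mathbb E[y\,h(x)]|\ge\alpha_1$.

### 5.2 Proof

**Decomposing the target.** Let $\mathcal C$ be the space of vectors that are constant on each coordinate. Its orthogonal complement is the space of centered vectors. Every $\phi\in\mathcal E\oplus\mathcal C$ has $\|\phi\|_\infty\le(\Lambda+1)\|\phi\|$, and therefore $\|\phi\mathbb 1_V\|\le\|\phi\|/2$.

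Choose $\phi\in\mathcal E\oplus\mathcal C$ to minimize $\|(w-\phi)\mathbb 1_{V^c}\|$, and let $r=(w-\phi)\mathbb 1_{V^c}$. Then $r$ vanishes on $V$ and is orthogonal to $\mathcal E\oplus\mathcal C$. Also $\|\phi\|\le2\|\phi\mathbb 1_{V^c}\|\le2\|w\|$.

Now average the $\mathcal C$-component of $\phi$ over the coordinates. This does not change the function $\phi(x)$ or increase $\|\phi\|$, and it puts $\phi$ in $\mathcal E^+$. By the bound on the weights of $w$ and the choice of $\zeta_0$, we have $\zeta'\sum_v\phi_v^2\le c$.

Let $u(x)=\phi(x)+r(x)$ and $S^2=\mathbb Eu(x)^2$. Outside $\mathsf{Bad}$ we have $u(x)=w(x)$, so $S^2\ge1/2$. The space $\mathcal E$ is invariant under $B$. So (1) gives $\mathbb E[\phi(x)r(x)]=0$ and $\mathbb Er(x)^2\ge(1-c)\|r\|^2$. Hence

$$[\phi]\le1.01\,S,\qquad\|r\|\le1.01\,S .\tag{7}$$

**A majorant.** Write $r=r^{\rm lo}+r^{\rm hi}$, where $r^{\rm hi}$ keeps the entries with $|r_v|>\|r\|/\sqrt\kappa$. The support of $r^{\rm hi}$ has $p$-mass at most $\kappa$. Since $r$ is centered, $|\mathbb Er^{\rm lo}(x)|=|\mathbb Er^{\rm hi}(x)|\le\sqrt\kappa\,\|r\|$.

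Applying (R2) with $\theta=\kappa^{-1/2}$ gives $(\mathbb Er^{\rm lo}(x)^4)^{1/4}=O(L^8)\|r\|$. We have $(\tau-A)_+\le\tau^2/A$ for $A>0$. So for a suitable $\Gamma=\Theta(L^{16})$, the function $R(x)=(|r^{\rm lo}(x)|-\Gamma\|r\|)_+$ satisfies

$$(\mathbb ER^2)^{1/2}\le c\|r\| .\tag{8}$$

Set $\beta_1=(c/\Gamma)^2$. Expand $\phi=\sum_lt_l\psi^l$, and define

$$\omega(x)=\sum_l|t_l|\,|\psi^l(x)|+\sum_{v\in x}|r^{\rm hi}_v|+\Gamma\|r\| .$$

Then $|u|\le\omega+R$.

We bound the $L^2(\nu)$ norm of each of the three terms of $\omega$ on $\mathsf{Bad}$.

- The first term is at most $[\phi]\sqrt\ell$. By condition 3, its norm is at most $\sqrt c\,[\phi]$.
- Expand the square of the second term. The diagonal contributes at most $9c\|r\|^2$, by condition 2 and because $r$ vanishes on $V$. The rest contributes at most $2c\|r\|^2$, by (R3).
- By condition 1, the third term has norm at most $c\|r\|$.

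With (7), this gives

$$(\mathbb E[\omega^2\mathbb 1_{\mathsf{Bad}}])^{1/2}\le1.01\big(\sqrt c+\sqrt{11c}+c\big)S\le S/20 .\tag{9}$$

**The correlation.** Outside $\mathsf{Bad}$, we have $y\,u\,\mathbb 1[\ell\le M]=|u|$. By (7), (8), (9) and Cauchy–Schwarz,

$$\mathbb E\big[y\,u\,\omega\,\mathbb 1[\ell\le M]\big]\ \ge\ \mathbb E[|u|\omega]-2\,\mathbb E[|u|\omega\mathbb 1_{\mathsf{Bad}}]\ \ge\ S^2-\mathbb E[|u|R]-\frac{S^2}{10}\ \ge\ \frac{S^2}2 .$$

The function $u\,\omega\,\mathbb 1[\ell\le M]$ is a linear combination of tests. We have $|t_l|\le[\phi]$ and $|r_v|\le\sqrt{8dq}\,\|r\|$, so its coefficients have total absolute value at most $\mathrm{poly}\cdot S^2$. Hence one of the tests has noticeable correlation with $y$. ∎

## 6 The Weak Learner

### 6.1 Algorithm and Theorem Statement

**Theorem 7.** There are $\beta=\Theta(L^{-32})$ and a noticeable $\alpha$ with the following property. Under Assumption 1, given $\mu\le\mu_0$ with $|\mu|\ge\delta$, Algorithm 2 runs in polynomial time. It returns either a $\beta$-witness for $\mu$, or a function $h:\Omega\to[-1,1]$ with $\sum_{(x,y)}\mu(x,y)\,y\,h(x)\ge\alpha$. The function $h$ is evaluated by a fixed program with $\mathrm{poly}$ real parameters, arithmetic operations and comparisons, independently of the number of examples.

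We use the parameters

$$\gamma=c^2\kappa,\qquad\beta=\min\Big\{\frac{c\beta_1}4,\frac{c^2\gamma}{8k}\Big\},\qquad m_{\min}=\Big(\frac{\delta^2}{64}\Big)^{1/c'},\qquad\zeta=\zeta_0m_{\min},\qquad H=\frac{2dq}c\ln\Big(1+\frac d\zeta\Big).$$

Choose $M=\mathrm{poly}$ so large that $k/M\le\min\{\gamma/(2H),\ \beta_1/2,\ c/(8dq)\}$.

The state of the algorithm consists of a weighting $m$, a product distribution $Q$ and a number $W$. We write $\nu=m/|m|$ and $m(v)=m(v\in x)$. To *kill* a value $v$ is to set $m$ to zero on the examples containing $v$, multiply $W$ by $1-Q(v)$, and condition $Q$ on avoiding $v$.

> **Algorithm 2: WeakLearn$(\mu)$**
>
> Start with $(m,Q,W)=(\mu,Q^0,4)$. After each kill, increment or filter step, if $|m|\ge4W$, return $m$ as a witness.
>
> 1. *(Start an epoch.)* While some live $v$ has $p(v)<Q(v)/2$, kill it. Then set $m_0=m$.
> 2. Run Theorem 4 on $(\nu,Q)$. If it gives a witness, scale it by $|m|$ and return it. If it gives an increment $(g,s)$, do the following and go to step 1.
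>    - Restrict $m$ to $\{g\ge s\}$, and multiply $W$ by $4e^{-s}\mathbb E_Qe^g$.
>    - Replace $Q$ by the product distribution proportional to $Qe^g$. Then mix each marginal, with weight $1/d$, with the uniform distribution on its live values.
> 3. Compute $\ell$ with $\zeta'=\zeta/|m|$. If some test $h$ has $|\mathbb E[yh]|\ge\alpha_1$, return $\pm\pi h$ with the matching sign. Here $\pi(x)$ is the product of all factors by which $m$ has been multiplied.
> 4. *(Filter.)* If $\mathbb E[\ell\,\mathbb 1[\ell>M]]\ge c/2$, multiply $m$ by $\mathbb 1[\ell\le M]$ (a *hard* step). Otherwise multiply it by $1-\ell\,\mathbb 1[\ell\le M]/M$ (a *soft* step).
> 5. If step 4 has removed mass at least $\gamma|m_0|$ in this epoch, return $m_0$ as a witness.
> 6. While some live $v$ has $m(v)<m_0(v)/2$, kill it. Go to step 2.

### 6.2 Proof

We first show that a small set of examples cannot spoil many values. Let $\nu'\le\nu$. A sequence of distinct live values $v_1,v_2,\dots$ is a *cascade* for $\nu'$ if, for every $t$,

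$$\nu'(v_t\in x)+\nu(v_t\in x\text{ and }v_s\in x\text{ for some }s<t)\ \ge\ 4c\,p(v_t).$$

**Lemma 8.** If $\nu$ is regular and $|\nu'|\le c^2\kappa$, then the set $V$ of values in any cascade has $p(V)\le|\nu'|/(2c)$.

*Proof.* We use induction on the length. If the bound holds before the last value $v$, then $4c\,p(v)\le|\nu'|+|\nu'|/(2c)$. So $p(V)\le|\nu'|/c^2\le\kappa$. Let $J(x)$ count the values of $V$ in $x$. Summing the cascade inequalities gives

$$4c\,p(V)\le\sum\nu'J+\mathbb E(J-1)_+\le|\nu'|+2\,\mathbb E(J-1)_+\le|\nu'|+\mathbb EJ(J-1).$$

By (R3), the last term is at most $2c\,p(V)$. ∎

We now prove Theorem 7. The first three parts establish, by induction over the execution, that every call to Theorem 4 is valid.

**Marginals are stable within an epoch.** Let $\nu_0,p_0,Q_0$ describe the state at the end of step 1, so that $Q_0(v)\le2p_0(v)$. If the epoch reaches step 4, then $\nu_0$ is regular.

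The values killed in step 6 form a cascade in $\nu_0$ for the weighting removed by step 4, divided by $|m_0|$. By Lemma 8, they have total $p_0$-mass at most $\gamma/(2c)$, and hence total $Q_0$-mass at most $1/2$. A single filter step removes at most a $k/M$ fraction of the mass. Therefore $|m|\ge|m_0|/2$ throughout the epoch. At step 2, every live $v$ has $m(v)\ge m_0(v)/2$ and

$$Q(v)\le2Q_0(v)\le4p_0(v)\le8p(v).$$

The mixing in step 2 maintains $Q(v)\ge1/(dq)$. This proves (D1).

**The mass stays noticeable.** Consider the potential $\Psi=|m|^{1+c'}/W$, which is initially at least $\delta^2/4$.

- A kill in step 1 does not decrease $\Psi$, since $(1-p(v))^2\ge1-Q(v)$.
- Steps 4 and 6 together lose at most a factor of $4$ in an epoch.
- An increment gains a factor of at least $32/4=8$.

So $\Psi\ge\delta^2/16$ always, and $\Psi$ at least doubles from the start of one epoch to the next. As long as the algorithm continues, $|m|<4W$, and so $\Psi<4|m|^{c'}\le4$. It follows that there are at most $3L$ increments, and that while the algorithm continues,

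$$|m|\ge m_{\min},\qquad W/|m|\le16/\delta^2\le e^{2L}.\tag{10}$$

**Domination is preserved.** Let $Z$ be the set of points that contain only live values and lie in all the halfspaces $\{g\ge s\}$ used so far. It is an intersection of at most $3L+1$ halfspaces, and it contains the support of $m$. We maintain

$$4Q^0(x)\le W\,Q(x)\qquad\text{for all }x\in Z .$$

Kills clearly preserve this inequality. On $\{g\ge s\}$, the old $Q$ is at most $e^{-s}\mathbb E_Qe^g$ times the tilted one. Mixing then loses at most a factor $(1-1/d)^{-d}\le4$. So increments preserve it too.

By Assumption 1, $m^{\rm cl}(A)\le WQ(A)+\xi$ for every threshold set $A$ of degree at most four. Integrating over superlevel sets and using (10) gives (D2) with $\xi'=\xi/m_{\min}$.

Suppose the algorithm stops because $|m|\ge4W$. The last change lost at most a factor $e^{O(L)}$ of the mass, so $|m|$ is noticeable. Then $|m^{\rm cl}|\le W+\xi\le|m|/2$, and $m$ is a valid witness.

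**Epochs are short.** A soft step removes mass at least $|m|(1-c)/(2M)\ge|m_0|/(10M)$. So an epoch has at most $10M$ soft steps.

For the hard steps, let $\mathbf x\in\{0,1\}^{dq}$ be the indicator vector of the values in $x$, and put

$$\mathbf A=\zeta I+\sum_{(x,y)}m(x,y)\,\mathbf x\mathbf x^\top .$$

Since $[\phi]^2=\phi^\top\mathbf A\phi/|m|$, we have $\ell(x)\le|m|\,\mathbf x^\top\mathbf A^{-1}\mathbf x$. A hard step thus subtracts from $\mathbf A$ a positive semidefinite matrix $\mathbf D$ with $\mathrm{tr}(\mathbf A^{-1}\mathbf D)\ge c/2$. This decreases $\ln\det\mathbf A$ by at least $c/2$.

The matrix $\mathbf A$ never increases, and $\zeta I\preceq\mathbf A\preceq(d+\zeta)I$. So there are at most $H$ hard steps. In one epoch they remove mass at most $Hk|m_0|/M\le\gamma|m_0|/2$.

The algorithm therefore makes $\mathrm{poly}$ steps. Each factor of $\pi$ is a simple function of one quadratic polynomial in $\mathbf x$, which gives the claim about evaluating $h$. A hypothesis returned in step 3 has advantage at least $\alpha:=m_{\min}\alpha_1$.

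**Step 5 returns a witness.** Suppose that $|\nu_0^{\rm cor}|<\beta$. We show that step 5 does not return in this epoch.

Let $V$ be the set of values in a maximal cascade for $\nu_0^{\rm cor}$. Let $\mathsf{Bad}_0$ consist of the examples that are corrupted or contain a value of $V$. By Lemma 8 and maximality,

$$p_0(V)\le\frac\beta{2c},\qquad\nu_0(\mathsf{Bad}_0)\le\frac\beta c,\qquad m_0(\mathsf{Bad}_0\cap\{v\in x\})\le4c\,m_0(v)\quad(v\notin V).$$

Consider any soft step of the epoch, and let $\mathsf{Bad}=\mathsf{Bad}_0\cup\{\ell>M\}$. We have $|m|\ge|m_0|/2$, $m(v)\ge m_0(v)/2$ for live $v$, and $\nu(\ell>M)\le k/M$. Therefore $p(V)\le\kappa$, and conditions 1 and 2 of Theorem 6 hold.

No test succeeded in step 3, so condition 3 fails. Because the step is soft, this gives

$$\mathbb E\big[\ell\,\mathbb 1[\ell\le M]\,\mathbb 1_{\mathsf{Bad}_0}\big]\ge c/2 .$$

Since $\mathbb E\ell\le k$, at least a $c/(2k)$ fraction of the mass removed in this step lies in $\mathsf{Bad}_0$. The set $\mathsf{Bad}_0$ is fixed for the whole epoch. So all the soft steps together remove at most $(2k/c)(\beta/c)|m_0|\le\gamma|m_0|/4$. Including the hard steps, the total stays below $\gamma|m_0|$, as required. ∎

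## 7 Putting Everything Together

### 7.1 Boosting

**Theorem 9.** Under Assumption 1, Algorithm 1 runs in polynomial time and returns $h$ with

$$\mu_0(h(x)\ne y)\le O(L^{32})\,|\mu_0^{\rm cor}|+\delta .$$

The output lies in a fixed class of VC dimension $\mathrm{poly}$.

*Proof.* Let $\Phi(t)=\int_t^\infty\min\{1,(1-\tau)_+\}\,d\tau$. The potential $\sum\bar\mu(x,y)\Phi(yF(x))$ is nonnegative and starts at no more than $1/2$. The derivative of $\Phi$ is $1$-Lipschitz, so adding $\alpha h$ to $F$ decreases the potential by at least $\alpha^2/2$. Subtracting a witness does not increase it. Hence at most $1/\alpha^2$ hypotheses are added.

Each witness has noticeable mass, so only $\mathrm{poly}$ witnesses are subtracted. At least a $\beta$ fraction of each is corrupted, so their total mass is at most $|\mu_0^{\rm cor}|/\beta$.

At termination, $\mu=\bar\mu$ on every misclassified example. These examples therefore have $\bar\mu$-mass less than $\delta$, which gives the error bound.

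A class evaluated by a program with $n$ real parameters and $t$ arithmetic operations and comparisons has VC dimension $O(nt)$ [GJ95]. Here $n,t\le\mathrm{poly}$. ∎

### 7.2 Real-Valued Features

Let $\mathcal H$ be the class of functions on $\mathbb R^d$ that equal $+1$ when $\sum_iw_i(x_i)\ge\tau$ and $-1$ otherwise, where each $w_i:\mathbb R\to\mathbb R$ is monotone. We also allow a strict inequality. This class contains all halfspaces.

**Lemma 10.** Let $P$ be a product distribution on $\mathbb R^d$ and let $\varepsilon'\in(0,1)$. From $\mathrm{poly}(d/\varepsilon')$ samples we can partition each axis into at most $q=\mathrm{poly}(d/\varepsilon')$ cells, and compute a product distribution $Q^0$ on the cells. With probability $0.998$, the following hold.

1. Every $f\in\mathcal H$ agrees with an additive threshold function $\tilde f$ of the cells, except on $P$-mass $\varepsilon'$.
2. Every $Q^0(v)\ge1/(dq)$, and $P\le4Q^0$ as distributions on the cells.

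*Proof.* On each axis, take as cells the sampled points and the open intervals that they cut out. By the $\varepsilon$-net theorem for intervals, with probability $0.999$ every open cell has marginal mass at most $\varepsilon'/d$.

Choose a representative of each cell independently, from the marginal conditioned on that cell (arbitrarily for null cells). Let $\tilde f$ evaluate $f$ at the representatives. Replace the coordinates of $x\sim P$ by their representatives one at a time. When the other coordinates are fixed, $f$ is monotone in $x_i$. So it is nonconstant on at most one cell, and that cell is open. Each replacement therefore changes $f$ with probability at most $\varepsilon'/d$. Some choice of representatives then satisfies the first claim.

Using fresh samples, estimate all cell probabilities within $1/(dq)$. Mix each estimated marginal, with weight $1/d$, with the uniform distribution on its cells. Then $Q^0(v)\ge1/(dq)$ and $Q^0(v)\ge(1-1/d)P(v)$, which gives the second claim. ∎

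**Theorem 11 (Main theorem).** Let $D$ be a distribution on $\mathbb R^d\times\{\pm1\}$ whose marginal is an arbitrary unknown product distribution, and let $\mathrm{opt}=\inf_{f\in\mathcal H}\Pr_D[f(x)\ne y]$. There is an algorithm with time and sample complexity $\mathrm{poly}(d,1/\varepsilon)$ that, with probability at least $0.99$, outputs $h$ with

$$\Pr_D[h(x)\ne y]\le O\big(\mathrm{opt}\cdot\log^{32}(2/\mathrm{opt})\big)+\varepsilon .$$

If some coordinates take values in known sets of size $q$, their functions $w_i$ may be arbitrary, and the complexity is also polynomial in $q$.

*Proof.* Let $\varepsilon'=\varepsilon/(C\log^{32}(2/\varepsilon))$ for a large constant $C$. Apply Lemma 10, leaving the categorical coordinates unchanged. We obtain $Q^0$ and an additive threshold function $\tilde f$ of the cells with error at most $\mathrm{opt}+2\varepsilon'$.

Draw $N$ fresh labeled examples and give each mass $1/N$. Call an example clean if $y=\tilde f(x)$. Consider all powers of two $\delta\in[\varepsilon/16,1/2]$. For a sufficiently large $N=\mathrm{poly}(d,q,1/\varepsilon)$, the VC theorem gives the following with probability $0.999$, for all these $\delta$:

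- Assumption 1 holds;
- $|\mu_0^{\rm cor}|\le\mathrm{opt}+3\varepsilon'$;
- the empirical and true errors differ by at most $\varepsilon'$ on the class in Theorem 9.

Run Algorithm 1 for each $\delta$, and keep the output with the smallest empirical error. One choice of $\delta$ lies between $\frac12\max\{\mathrm{opt},\varepsilon/8\}$ and $\max\{\mathrm{opt},\varepsilon/8\}$. By Theorem 9, the selected hypothesis has true error at most

$$O\big(\log^{32}(2/\delta)\big)(\mathrm{opt}+3\varepsilon')+\delta+\varepsilon'$$

for this $\delta$. This is the claimed bound. ∎

## 8 Learning with Contamination

In the bounded contamination model [BEK02], an adversary inspects $N$ independent examples from $D$. It then replaces up to $\eta N$ of them, features and labels, with examples of its choice.

**Theorem 12.** In the setting of Theorem 11, suppose that the $N=\mathrm{poly}(d,1/\varepsilon)$ labeled examples are contaminated at rate $\eta$. Suppose also that the learner can draw clean unlabeled examples. Then in time $\mathrm{poly}(d,1/\varepsilon)$, with probability at least $0.99$, it finds $h$ with

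$$\Pr_D[h(x)\ne y]\le O\big((\mathrm{opt}+\eta)\log^{32}(2/(\mathrm{opt}+\eta))\big)+\varepsilon .$$

*Proof.* We may assume $\mathrm{opt}+\eta\le1/2$. Use the unlabeled examples for Lemma 10. Call a labeled example clean if the adversary left it in place and $y=\tilde f(x)$.

The clean examples are a subset of the original sample. Assumption 1 only bounds their mass from above, so it still holds. We have $|\mu_0^{\rm cor}|\le\mathrm{opt}+\eta+3\varepsilon'$. The empirical error of any hypothesis on the original and contaminated samples differs by at most $\eta$. The proof of Theorem 11 now applies with $\mathrm{opt}+\eta$ in place of $\mathrm{opt}$. ∎

## 9 Arbitrary Monotone Activations

**Theorem 13.** Let $D$ be a distribution on $\mathbb R^d\times[0,1]$ whose marginal is an unknown product distribution. Let

$$\mathrm{opt}=\inf\ \mathbb E_D\Big(y-\sigma\Big(\sum_iw_i(x_i)\Big)\Big)^2,$$

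where the infimum is over monotone functions $w_i$ and nondecreasing $\sigma:\mathbb R\to[0,1]$. In time $\mathrm{poly}(d,1/\varepsilon)$, with probability at least $0.99$, we can find $h$ with

$$\mathbb E_D(y-h(x))^2\le O\big(\mathrm{opt}\cdot\log^{32}(2/\mathrm{opt})\big)+\varepsilon .$$

*Proof.* Take $\varepsilon'$ as in the proof of Theorem 11, and let $n=\lceil1/\varepsilon'\rceil$. For $t\in[n]$, let $y_t=+1$ if $y>t/n$ and $y_t=-1$ otherwise. For $b\in\{\pm1\}^n$, define

$$\mathrm{cost}(b,y)=\frac1n\sum_t|y-t/n|\,\mathbb 1[b_t\ne y_t].$$

We use two facts about this cost.

- If $b_t=+1$ exactly when $a>t/n$, for some $a\in[0,1]$, then $\mathrm{cost}(b,y)\le\frac12(y-a)^2+O(1/n)$.
- If $b$ is arbitrary and $a$ is its fraction of $+1$ entries, then $\mathrm{cost}(b,y)\ge\frac12(y-a)^2-O(1/n)$.

The first is a Riemann sum. For the second, at least $n|y-a|-1$ grid points on one side of $y$ are misclassified, and they are spaced $1/n$ apart.

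Thresholding a nearly optimal model at $t/n$ gives a function $f_t\in\mathcal H$. By the first fact, $(f_t)_t$ has expected cost at most $\mathrm{opt}/2+O(\varepsilon')$.

Apply Lemma 10 once. For each $t$, run Algorithm 1 with labels $y_t$ and masses $|y-t/n|/N$. The masses are at most $1/N$, so Assumption 1 holds with target $\tilde f_t$. Uniform convergence extends to these weighted errors by integrating over the level sets of the weight. By Theorem 9, the outputs $(h_t)_t$ have expected cost

$$O(L^{32})(\mathrm{opt}+\varepsilon')+\delta .$$

Let $h(x)$ be the fraction of indices $t$ with $h_t(x)=+1$. By the second fact, its squared loss is at most twice this cost plus $O(\varepsilon')$. Try the same values of $\delta$ as in Theorem 11, and select the best $h$ on a fresh sample. ∎

## A Auxiliary Tools

We use Rosenthal's inequality in Hilbert space [Pin94]. For independent mean-zero random vectors $Y_i$ and $r\ge2$,

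$$\mathbb E\Big|\sum_iY_i\Big|^r\le(Cr)^r\Big[\Big(\sum_i\mathbb E|Y_i|^2\Big)^{r/2}+\sum_i\mathbb E|Y_i|^r\Big].\tag{11}$$

The following consequence is of a standard type (see [GLZ00]).

**Lemma 14.** A chaos $F$ of size at most one satisfies $(\mathbb E_Q|F|^r)^{1/r}=O(r^2)$ for all $r\ge2$.

*Proof.* All expectations are under $Q$. By (11), the linear part has $L^r$ norm $O(r)$. The quadratic part is twice the average, over a uniformly random $I\subseteq[d]$, of

$$\sum_{i\in I}Y_i,\qquad\text{where }Y_i=\sum_{j\notin I}h_{ij}(x_i,x_j).$$

By the triangle inequality it suffices to treat a fixed $I$. Conditioning on the coordinates outside $I$ and applying (11), we get

$$\mathbb E\Big|\sum_{i\in I}Y_i\Big|^r\le(Cr)^r\Big[\mathbb E\Big(\sum_{i\in I}\mathbb E_{x_i}|Y_i|^2\Big)^{r/2}+\sum_{i\in I}\mathbb E|Y_i|^r\Big].$$

The first term in the bracket equals $\mathbb E|\sum_{j\notin I}H_j(x_j)|^r$, where $H_j(b)=(h_{ij}(\cdot,b))_{i\in I}$ is viewed in the direct sum of the vector-valued spaces $L^2(Q_i)$. The size bound gives $|H_j|\le1$ and $\sum_j\mathbb E|H_j|^2\le1$. By (11), this term is at most $2(Cr)^r$.

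For the second term, condition on $x_i=a$, and put $s_i(a)=\sum_{j\notin I}\mathbb E|h_{ij}(a,x_j)|^2\le1$. Since $|h_{ij}|\le1$, inequality (11) gives $\mathbb E[|Y_i|^r\mid x_i=a]\le2(Cr)^rs_i(a)$. Also $\sum_{i\in I}\mathbb Es_i(x_i)\le1$, so the second term is at most $2(Cr)^r$ as well. The total is at most $4(Cr)^{2r}$. ∎
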